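# The Exact Power of $p$ Passes in Streaming Submodular Maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every $p$, the best approximation ratio of a small-memory $p$-pass algorithm for maximizing a monotone submodular function under a cardinality constraint. It is
$$\rho_p=1-\Big(\frac{p}{p+1}\Big)^p .$$
Beating $\rho_p$ by a constant requires $\Omega(n^{1/p})$ bits on streams of $n$ items. This holds for maximum coverage, with constant solution size and unlimited computation. The exponent $1/p$ is also optimal. Previously only the case $p=1$ was settled.

For a knapsack constraint with budget $K$, we attain $\rho_p-\varepsilon$ in $p$ passes with memory polynomial in $K$. We also attain $1-1/e-\varepsilon$ in $O(1/\varepsilon)$ passes with memory nearly linear in $K$. The best previous ratio in that setting was $1/2-\varepsilon$.

## 1. Introduction

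A stream of $n$ items arrives in adversarial order, the same in every pass. The objective $f$ is monotone and submodular, with $f(\emptyset)=0$. We write $f(X\mid S)=f(X\cup S)-f(S)$.

Under a *cardinality constraint*, the algorithm outputs at most $k$ items of the stream. Under a *knapsack constraint*, each item $z$ has an integer cost $1\le c(z)\le K$, and the output must cost at most $K$. We assume $k,K\ge2$. Our algorithms query $f$ only on sets, possibly infeasible, of stored items and the current item.

### Previous results

**Cardinality.** One pass gives $1/2-\varepsilon$ [3]. With $O(1/\varepsilon)$ passes one gets $1-1/e-\varepsilon$, as shown by McGregor and Vu [14] for coverage and by Huang and Kakimura [10] in general. Norouzi-Fard et al. [16] obtain $\rho_p-\varepsilon$ in $p$ passes. The first values of $\rho_p$ are $1/2$, $5/9$ and $37/64$.

With small memory, no constant number of passes beats $1-1/e$ [14]. Feldman, Norouzi-Fard, Svensson and Zenklusen [8] proved that $1/2$ is optimal for one pass.

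For $p\ge2$, the best hardness result is due to Hajiaghayi, Mittal and Monemizadeh [9]. It bounds the ratio by $1-1/e-1/(20000p)$, for algorithms with $k^2/2^{64p}$ bits and polynomially many queries. So the two-pass ratio was only known to lie between $0.5555$ and $0.6321$.

**Knapsack.** Huang and Kakimura obtained $0.4-\varepsilon$ in one pass [11] and $1/2-\varepsilon$ in $O(1/\varepsilon)$ passes [10]; see also [2]. Udwani [17] obtains $1/2-\varepsilon$ with memory polynomial in $n$.

### New results

Hidden constants may depend on the fixed parameters $p,b,\varepsilon$. Those in $O(\varepsilon)$ and $O(1/\varepsilon)$ are absolute.

**Theorem 1.** *Fix $p\ge1$ and $b,\varepsilon>0$, and let $k$ and $n/k$ be sufficiently large. Consider streams of at most $n$ subsets of a universe of size $O(k\log n)$. Any randomized $p$-pass algorithm that distinguishes the following cases with probability $2/3$ uses $\Omega((n/k)^{1/p})$ bits.*

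- *YES: some family of at most $k$ sets covers at least a $1-\varepsilon$ fraction of the universe.*
- *NO: every family of at most $bk$ sets covers at most a $1-(1+b/p)^{-p}+\varepsilon$ fraction.*

*This holds even if the sets come from a catalogue of $n^{O(1)}$ sets known in advance.*

The same memory bound applies to any algorithm with expected ratio $\rho_p+\varepsilon$. To see this, use Theorem 1 with $b=1$ and error $\varepsilon/4$. On a YES instance, the output covers more than $\rho_p+\varepsilon/4$ with probability at least $\varepsilon/2$. On a NO instance it never does. So $O(1/\varepsilon)$ parallel copies distinguish the cases. Each item has an $O(\log n)$-bit name and the catalogue is public, so value queries do not help.

The memory exponent cannot be improved.

**Theorem 2.** *For every $p$ there is a constant $\tau_p>0$ and a randomized $p$-pass algorithm for the cardinality problem that, given $n$, stores $O(kn^{1/p}\log^2 n)$ items and achieves ratio $\rho_p+\tau_p$ with probability at least $1-1/n$.*

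**Theorem 3.** *Fix $p$ and $\varepsilon>0$. The knapsack problem has deterministic algorithms with the following guarantees.*

| | passes | value / OPT | output cost | items stored |
|---|---|---|---|---|
| (a) | $O(1/\varepsilon)$ | $1-1/e-\varepsilon$ | $\le K$ | $O(K\log K)$ |
| (b) | $p$ | $\rho_p-\varepsilon$ | $\le K$ | $O(K^{O(1/\varepsilon)})$ |
| (c) | $p$ | $\rho_p-\varepsilon$ | $\le(1+\varepsilon)K$ | $O(K\log K)$ |

*Algorithms (a) and (c) make $O(n\log^2K)$ queries.*

Suppose memory is limited to an arbitrary function of the budget times $n^{o(1)}$. Then **the optimal $p$-pass ratio is exactly $\rho_p$, for both constraints**. Since $\rho_p=1-1/e-1/(2ep)+O(p^{-2})$ as $p\to\infty$, reaching $1-1/e-\varepsilon$ takes $(1+o(1))/(2e\varepsilon)$ passes as $\varepsilon\to0$. In particular, the number of passes in (a) is optimal up to a constant factor.

### Ideas and credit

As in [8], we hide each optimal set among decoys, and only later sets reveal which one it is. Nested hard instances appear in [1, 6, 9], and tree pointer jumping was applied to set cover in [6].

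The new ingredient is a one-pass gadget that can be nested without loss. A point of the universe is born at a random time. It is exposed to decoys until an optimal set claims it, so its lifetime is geometric. Decoys bought at rate $x$ then miss it with probability about $1/(1+x)$, rather than $e^{-x}$. Nesting $p$ levels gives $\prod_j1/(1+x_j)$, which is at least $(1+1/p)^{-p}$ when $\sum_jx_j\le1$.

Theorem 2 combines the thresholds of [16] with sample-and-prune [13]. Theorem 3 uses guessed marginal values [4, 7] and branching on the first good item to arrive [12]. Its new steps are a way to advance large and small items together within one pass (Lemma 8), and a random-permutation argument that removes the need to guess exact costs (Section 5.4).

## 2. The set system

Fix $q\in(0,1)$ and positive integers $m,N$. Consider the tree of depth $p$ in which each internal node $w$ has children $w(i,a)$ for $i\in[m]$ and $a\in[N]$. The *type* of a node is the sequence of indices $i$ on its path from the root.

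Each internal node $w$ has *pointers* $J_{w,1},\dots,J_{w,m}\in[N]$. The children $w(i,J_{w,i})$ are *marked*. A leaf is *special* if all non-root nodes on its path are marked. There is exactly one special leaf of each type in $[m]^p$. In this section the pointers are fixed arbitrarily.

For now, the universe is a probability space. A random point consists of the following independent variables:

- a uniform birth time $\beta_w\in[m]$ for each internal node $w$;
- a Bernoulli$(q)$ bit $\xi_w$ for each non-root node $w$.

The *region* of a child is the event
$$Z_{w(i,a)}=\big\{\beta_w\le i,\quad \xi_{w(t,J_{w,t})}=0\text{ for all }\beta_w\le t<i,\quad \xi_{w(i,a)}=1\big\}.$$
The definition has the following property.

> **(P)** The only pointers on which $Z_{w(i,a)}$ depends are $J_{w,t}$ with $t<i$.

For a leaf $u$ below $w$, let $S^w_u$ be the intersection of the regions on the path from $w$ to $u$, excluding that of $w$. The set of leaf $u$ is $S_u=S_u^{\rm root}$.

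Regions on a path are independent, and
$$\Pr[Z_{w(i,a)}]=\frac1m\sum_{\beta\le i}(1-q)^{i-\beta}q\le\frac1m .$$
Hence, if $w$ has height $h$,
$$\Pr[S^w_u]\le m^{-h}.\tag{1}$$

**Lemma 4.** *The sets of the special leaves cover measure at least $1-p/(qm)$.*

*Proof.* A point lies in the region of at most one marked child of $w$. It lies in none with probability $\frac1m\sum_{\beta=1}^m(1-q)^{m-\beta+1}\le1/(qm)$. Starting at the root, move to the marked child whose region contains the point. Each step uses fresh variables, so this reaches a leaf with probability at least $1-p/(qm)$. ∎

Let $\Lambda$ be geometric, with $\Pr[\Lambda=\ell]=q(1-q)^{\ell-1}$ for $\ell\ge1$. For $x\ge0$ define
$$g(x)=\mathbb E\,(1-q)^{\Lambda x}=\frac{q}{(1-q)^{-x}-1+q},\qquad \psi_h(x)=g(x/h)^h,\qquad\psi_0\equiv1.$$
The function $g$ is nonincreasing, and it is log-convex by Hölder's inequality. The same holds for each $\psi_h$. Moreover,
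$$g(x)\,\psi_{h-1}(y)\ge\psi_h(x+y),\tag{2}$$
by log-convexity for $h\ge2$ and by monotonicity for $h=1$. Finally, $g(x)\to1/(1+x)$ as $q\to0$.

**Lemma 5.** *If $\mathcal F$ is a family of non-special leaves, their sets leave measure at least $\psi_p(|\mathcal F|/m^p)$ uncovered.*

*Proof.* We prove the following by induction on the height $h$ of a node $w$. Suppose every $u\in\mathcal F$ lies below $w$, and its path from $w$ contains an unmarked node other than $w$. Then
$$\Pr\Big[\text{the point is outside }\bigcup_{u\in\mathcal F}S^w_u\Big]\ge\psi_h(|\mathcal F|/m^h).$$
For $h=0$ the family is empty.

Let $h\ge1$. Let $x_im^{h-1}$ be the number of leaves of $\mathcal F$ below the unmarked children $w(i,\cdot)$. Let $y_im^{h-1}$ be the number below the marked child $w(i,J_{w,i})$. Put $x_i=y_i=0$ for $i>m$. The averages $\bar x=\frac1m\sum_ix_i$ and $\bar y=\frac1m\sum_iy_i$ satisfy $\bar x+\bar y=|\mathcal F|/m^h$.

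Extend the sequence of marked bits $\xi_{w(t,J_{w,t})}$ to all $t>m$ by independent Bernoulli$(q)$ bits. Let $\beta=\beta_w$, and let $d$ be the first $t\ge\beta$ whose marked bit is $1$. Then $\Lambda=d-\beta+1$ is geometric and independent of $\beta$.

Condition on $\beta$ and the marked bits. For each child of $w$, consider the event that some leaf of $\mathcal F$ below it covers the point. These events are conditionally independent.

- A marked child $w(i,J_{w,i})$ can cover the point only if $i=d$. By induction, it then fails to do so with probability at least $\psi_{h-1}(y_d)$.
- An unmarked child $w(i,a)$ can cover the point only if $\beta\le i\le d$. Suppose it has $\nu$ leaves of $\mathcal F$ below it. By (1), it covers the point with probability $q\zeta$ for some $\zeta\le\min(1,\nu/m^{h-1})$. Since $\zeta\in[0,1]$, we have $1-q\zeta\ge(1-q)^\zeta\ge(1-q)^{\nu/m^{h-1}}$.

So the point is uncovered with conditional probability at least
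$$(1-q)^{x_\beta+\dots+x_{\beta+\Lambda-1}}\;\psi_{h-1}(y_{\beta+\Lambda-1}).$$

Now fix $\Lambda$ and average over $\beta$. The exponent has mean at most $\Lambda\bar x$, and the argument of $\psi_{h-1}$ has mean at most $\bar y$. The function $(x,y)\mapsto(1-q)^x\psi_{h-1}(y)$ is log-convex, hence convex, and is nonincreasing in each variable. By Jensen's inequality the average is at least $(1-q)^{\Lambda\bar x}\psi_{h-1}(\bar y)$.

Averaging over $\Lambda$ gives $g(\bar x)\psi_{h-1}(\bar y)$, and (2) completes the induction. ∎

**Choice of parameters.** Let $r=\lfloor k/m^p\rfloor$ and $N=\lfloor(n/k)^{1/p}\rfloor$. Take $r$ disjoint copies of the probability space, each of weight $1/r$. A leaf $u$ now contributes $r$ sets, namely $S_u$ in each copy. There are $r(mN)^p\le n$ sets in total.

The $rm^p\le k$ special sets cover at least $1-p/(qm)$. By Lemma 5 and convexity of $\psi_p$, any family of at most $bk$ non-special sets leaves uncovered at least
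$$\psi_p\big(bk/(rm^p)\big)\ge\psi_p\big(b(1+1/r)\big).$$
Choose $q$ small and then $m$ large, depending only on $p,b,\varepsilon$. For all large $k$, the special sets then cover at least $1-\varepsilon/2$, and the last display is at least $(1+b/p)^{-p}-\varepsilon/2$.

**A small universe.** Over all choices of pointers, at most $r(mN^m)^p\le n^m$ different sets occur. These form the catalogue. There are $n^{O(k)}$ unions of at most $\max(1,b)k$ catalogue sets. By Hoeffding's inequality and a union bound, some multiset of $O(k\log n)$ points approximates the measures of all these unions within $\varepsilon/2$. We take it as the universe. It does not depend on the pointers.

## 3. Proof of Theorem 1

### 3.1 Tree pointer jumping

We need a distributional form of a known bound (see [5]). We include a proof in the style of [15].

There are players $0,\dots,p$. Player $\ell<p$ holds an array $X_\ell:[N]^\ell\to[N]$, and player $p$ holds $X_p:[N]^p\to\{0,1\}$. All entries are independent and uniform. Let $U_0$ be the empty sequence, and let $U_{\ell+1}=(U_\ell,X_\ell(U_\ell))$.

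A deterministic protocol runs for $p$ rounds. In each round the players write $s$ bits each on a blackboard, in the order $p,p-1,\dots,0$. Let $\Pi$ be the transcript.

**Lemma 6.** *Conditioned on $(\Pi,U_p)$, the bit $X_p(U_p)$ has expected total variation distance from uniform at most*
$$\delta=p\sqrt{\big(p(p+1)s+p\log_2N\big)/N}.$$

*Proof.* Let $V_\ell$ consist of $U_\ell$ and the first $\ell$ rounds. Let $\delta_\ell$ be the expected distance from uniform of $X_\ell(U_\ell)$ given $V_\ell$. Then $\delta_0=0$. We show $\delta_{\ell+1}\le\delta_\ell+\delta/p$ for $\ell<p$.

Let $W$ consist of $V_\ell$ and the messages of players $p,\dots,\ell+1$ in round $\ell+1$. Each value of $V_\ell$, $W$ or $V_{\ell+1}$ defines a product set of inputs, so the arrays remain independent given that value. This has two consequences.

- Passing from $V_\ell$ to $W$ restricts only $X_{\ell+1},\dots,X_p$. So it does not change the law of $X_\ell$.
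- Passing from $W$ to $V_{\ell+1}$ restricts only $X_0,\dots,X_\ell$. So it does not change the law of $X_{\ell+1}$.

Let $d_a(W)\in[0,1]$ be the distance from uniform of $X_{\ell+1}(U_\ell,a)$ given $W$. The two facts give
$$\delta_{\ell+1}=\mathbb E\sum_a\Pr[X_\ell(U_\ell)=a\mid W]\,d_a(W)\le\delta_\ell+\mathbb E\,\frac1N\sum_ad_a(W).$$

By Pinsker's inequality, $d_a(W)^2$ is at most the entropy deficiency of that entry, meaning its maximum entropy minus its entropy given the value of $W$, in bits. By subadditivity, these deficiencies sum to at most the deficiency of the whole array. Hence
$$\mathbb E\sum_ad_a(W)^2\le I(X_{\ell+1};W)\le H(W)\le p(p+1)s+p\log_2N .$$
Cauchy–Schwarz gives $\mathbb E\frac1N\sum_ad_a(W)\le\delta/p$. ∎

### 3.2 The stream

Choose all pointers independently and uniformly. Give each leaf an independent uniform *presence bit*. List the leaves in lexicographic order of type, breaking ties in a fixed way. A leaf contributes its $r$ sets if its bit is $1$, and $r$ empty sets otherwise.

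Let $M=m^p$, and let $Y\in\{0,1\}^M$ list the presence bits of the special leaves, indexed by type. The vector $Y$ is uniform. By Section 2, $Y=\mathbf 1$ gives a YES instance and $Y=\mathbf 0$ gives a NO instance.

Take a correct algorithm with $s$ bits of memory, and let $\alpha(y)=\Pr[\text{it answers YES}\mid Y=y]$. Then
$$\alpha(\mathbf 1)-\alpha(\mathbf 0)\ge1/3.\tag{3}$$

Fix a type $\mathbf i=(i_1,\dots,i_p)$. The nodes of type $(i_1,\dots,i_\ell)$ are indexed by $[N]^\ell$. For $\ell<p$, let $X_\ell$ be the array of their pointers $J_{w,i_{\ell+1}}$. Let $X_p$ be the array of presence bits of the leaves of type $\mathbf i$. Then $X_p(U_p)=Y_{\mathbf i}$.

Let $R$ consist of all other pointers, all other presence bits, and the algorithm's coins. It is independent of the arrays. Given $R$, property (P) shows the following.

- Types before $\mathbf i$ depend on none of the arrays.
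- Type $\mathbf i$ depends only on $X_p$.
- Types that agree with $\mathbf i$ in the first $\ell$ coordinates, and exceed it in the next, depend only on $X_\ell$.

So the stream consists of consecutive segments known to players $p,p-1,\dots,0$, in that order. By writing memory states on the blackboard, the players simulate the algorithm with a protocol as in Lemma 6.

Next, every other coordinate $Y_{\mathbf i'}$ is a function of $(R,U_p)$. Indeed, the path to the special leaf of type $\mathbf i'$ follows $U_p$ while $\mathbf i'$ agrees with $\mathbf i$. After that it uses only pointers in $R$, and it ends at a bit in $R$.

Let $y,y'$ differ only in coordinate $\mathbf i$. Let $\mathcal E$ be the event that the algorithm answers YES and $Y$ agrees with $y$ outside that coordinate. This event is determined by $(R,\Pi,U_p)$. Applying Lemma 6 for each value of $R$ gives
$$2^{-M}|\alpha(y)-\alpha(y')|=\big|\Pr[\mathcal E,\,Y_{\mathbf i}=1]-\Pr[\mathcal E,\,Y_{\mathbf i}=0]\big|\le2\delta .$$

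Changing one coordinate at a time in (3), we get $1/3\le M2^{M+1}\delta$. Since $M$ is a constant, $s+\log N=\Omega(N)$. For large $N$ this gives $s=\Omega(N)=\Omega((n/k)^{1/p})$. ∎

## 4. Proof of Theorem 2

### 4.1 Guessing the optimum

All our algorithms take a guess $v$ and replace $f$ by $\min(f/v,1)$, which is again monotone and submodular. As in [3], we try all powers of $1+\varepsilon$ without an extra pass.

Let $\mu$ be the largest original singleton value seen so far. Guesses below $\mu/4$ are dropped. In the first pass, our algorithms accept an item only if its normalized value is $\Omega(1/K)$, where $K=k$ in this section. So for a suitable constant $C\ge1$, a copy with $v>CK\mu$ has accepted nothing, and it can be started when $\mu$ grows. Only $O(\log K)$ copies are active at a time. The first-pass sample below does not depend on $v$ and is shared by all copies.

### 4.2 The algorithm

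For $p=1$, store everything and run the greedy algorithm. Let $p\ge2$. After normalization, $f\le1$ and $f(O)=1$ for some $O$ with $|O|\le k$.

Let $\lambda=p/(p+1)$. Choose $\kappa>0$ small in terms of $p$, and then $\tau>0$ small in terms of $p$ and $\kappa$. Define
$$\theta_j=\lambda^j\ \ (0\le j<p),\qquad\theta_p=\lambda^p-\tau,\qquad\theta'_j=(\lambda^j+\lambda^{j+1})/2 .$$

Start with $S=\emptyset$, and let $E_0$ be the set of all items. In pass $j$, do the following.

1. Add to $S$ each arriving $z$ with $f(z\mid S)\ge\theta_j/k$.
2. If $j<p$, also draw $\Theta(kn^{1/p}\log n)$ independent uniform samples from $E_{j-1}$, if it is nonempty. After the pass, scan the samples and add each $z$ with $f(z\mid S)\ge\theta_j'/k$. Call the resulting set $S_j$, and define $E_j=\{z\in E_{j-1}:f(z\mid S_j)\ge\theta'_j/k\}$.
3. If $j=p$, also store $E_{p-1}$, up to $n^{1/p}$ items.

Membership in $E_j$ is tested using $S_1,\dots,S_j$. We output the better of two candidates. The first consists of the first $\min(k,|S|)$ items of $S$. The second, available if $|S_1|\le k$, is $S_1$ extended greedily from $E_{p-1}$ to at most $k$ items.

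**Memory.** We have $|S|\le k/\theta_p\le3k$. Given the earlier passes, $E_j$ is therefore one of at most $(n+1)^{3k}$ subsets of $E_{j-1}$. It contains no sample. By a union bound, with probability at least $1-1/n$ we have $|E_j|\le n^{-1/p}|E_{j-1}|$ for all $j<p$. In that case all of $E_{p-1}$ is stored.

**Value.** Call $1-f(S)$ the *gap*. After pass $j$, every item has marginal value below $\theta_j/k$, so the gap is at most $\theta_j$.

*Case 1: $1-f(S_j)\le\theta_j-\kappa$ for some $1\le j<p$.* Define $\phi=\theta_i$ on $(\theta_i,\theta_{i-1}]$ for $i=1,\dots,p$, except that $\phi=\theta_j'$ on $(\theta_j-\kappa,\theta_j]$. This function is nondecreasing. An item added when the gap is $x>\theta_p$ gains at least $\phi(x)/k$.

If the gap exceeded $\theta_p$ after $k$ additions, we would have $\int_{\theta_p}^1dx/\phi(x)\ge1$. But this integral equals
$$\sum_{i=1}^p\Big(\frac{\theta_{i-1}}{\theta_i}-1\Big)-\kappa\Big(\frac1{\theta_{j+1}}-\frac1{\theta'_j}\Big)=1+O(\tau)-\Omega(\kappa)<1 .$$
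If there are fewer than $k$ additions, the final gap is at most $\theta_p$ anyway. So the first candidate has value at least $\rho_p+\tau$.

*Case 2: $1-f(S_j)>\theta_j-\kappa$ for all $1\le j<p$.* The numbers $f(o\mid S_j)$, $o\in O$, are each at most $\theta_j/k$, and their sum exceeds $\theta_j-\kappa$. So only $O(\kappa k)$ of them are below $\theta'_j/k$. Hence $|O\setminus E_{p-1}|=O(\kappa k)$. Each missing item adds at most $1/k$ to $S_1$, so
$$f\big(S_1\cup(O\cap E_{p-1})\big)\ge1-O(\kappa).$$

Step 1 of the first pass reaches value at least $1-\lambda$, and $f(S_1)<1-\lambda+\kappa$. Therefore
$$|S_1|\le k(1-\lambda+\kappa)/\lambda+k\kappa/\theta_1'=k\big(1/p+O(\kappa)\big).$$
Each greedy step closes at least a $1/k$ fraction of the distance to $f(S_1\cup(O\cap E_{p-1}))$. So the second candidate has gap at most $\lambda e^{-(p-1)/p}+O(\kappa)$. Since $e^{-1/p}<\lambda$, this is below $\lambda^p-\tau$.

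In both cases the value is at least $\rho_p+\tau$. A fine enough grid of guesses gives Theorem 2 with $\tau_p=\tau/2$. ∎

## 5. Proof of Theorem 3

We prove the guarantees with loss $O(\varepsilon)$, which suffices. Assume $\varepsilon\le1/2$, and let $A=\lceil1/\varepsilon\rceil$. Let $O$ be an optimal solution.

### 5.1 Making room

**Lemma 7.** *There are disjoint $H,L\subseteq O$ and $\Delta\in\{\frac12,1,2,4,\dots\}$, with $\Delta\le K$, such that*
$$|H|\le A,\qquad c(L)\le2A\Delta,\qquad c(H\cup L)+\Delta<K+1,\qquad f(H\cup L)\ge(1-\varepsilon)f(O).$$

*Proof.* If $|O|\le A$, take $H=O$, $L=\emptyset$ and $\Delta=\frac12$.

Otherwise, sort $O$ by nonincreasing cost, and split it into $A$ groups by index modulo $A$. By submodularity, removing some group $G$ loses at most $f(O)/A$. Let $H$ consist of the items outside $G$ with index at most $A$. Let $L=O\setminus(G\cup H)$. Charging each item of $L$ to the nearest earlier item of $G$ gives $c(L)\le A\,c(G)$. Let $\Delta$ be the largest power of two not exceeding $c(G)$. ∎

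For (a) and (b) we use Lemma 7 and try all values of $\Delta$. For (c) we take $H=\emptyset$, $L=O$ and $\Delta=\varepsilon K$, which also satisfy $c(L)\le2A\Delta$. In every case it suffices to find a set of cost at most $c(H\cup L)+\Delta$. For (a) and (b), this uses that costs are integers.

By Section 4.1 we may assume $f\le1=f(H\cup L)$. Define the constants
$$\Gamma=24A^3,\qquad t=11A\Gamma,\qquad\eta=\frac1{(p+2)tA},$$
where $p=A$ in part (a). From now on, measure costs in units of $\Delta/\Gamma$. Then the available slack is $\Gamma$, and $c(L)\le2A\Gamma$.

### 5.2 Scripts

A *run* stores a list of *pieces*, each a set of items. It also maintains the distribution of a random union $W$ of pieces, initially empty. Write $F(W)=\mathbb Ef(W)$ and $F(X\mid W)=\mathbb Ef(X\mid W)$.

During a pass, the run executes a *script* of at most $t$ instructions. Each instruction starts reading where the previous one stopped. Let $h(X)=F(X\mid W)$, with $W$ taken at the start of the instruction. There are two kinds of instruction.

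- **Pick$(\hat c,\gamma)$.** If $\gamma=0$, do nothing. Otherwise, read up to the first item $z$ with $c(z)\le\hat c$ and $h(z)\ge\gamma$. Store the piece $\{z\}$, and include it in $W$ with an independent coin of bias $1/p$.
- **Collect$(\theta,\gamma)$.** Start with $B=\emptyset$. While $h(B)<\gamma$, read the next item $z$, and add it to $B$ if $c(z)\le1$ and $h(z\mid B)\ge\theta c(z)$. Store the piece $B$, and include it in $W$ with probability $1$.

The parameters are multiples of $\eta$, with $\gamma\in[0,1]$, $\theta\in[\eta,1/\eta]$ and $\hat c\in[0,2A\Gamma]$. In part (b) we also guess the exact costs of the items of $H$, in $O(K^A)$ ways, and allow these as values of $\hat c$. A run is discarded if the stream ends before its script does.

The algorithm runs all sequences of scripts in parallel. It outputs the best union of pieces from a single run that meets the cost limit.

**Resources.** For fixed guesses, the numbers of runs and pieces are constant. So every expectation can be computed exactly with $O(1)$ queries, and the algorithm is deterministic.

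A Collect piece satisfies $\eta\,c(B)\le h(B)\le1$, so it contains $O(\Delta)$ items. The values of $\Delta$ sum to $O(K)$. An accepted item has value at least $\eta/K$, as Section 4.1 requires. Summing over all guesses gives the memory and query bounds in Theorem 3.

### 5.3 A good script exists

We construct a random script using knowledge of $O$. This randomness is used only in the analysis. We write $\mathbf E$ for expectation over it.

The *target* is $T=H\cup L$ in parts (b) and (c), and $T=L$ in part (a). An item of $T$ is *large* if it lies in $H$ or costs more than $1$.

Cut $T$, in stream order, into consecutive blocks $T_1,T_2,\dots$. Each large item is its own block. The stretches between large items are cut greedily into *light* blocks of cost at most $1$. There are at most $3A\Gamma$ large items, and a stretch of cost $C$ gives at most $2C+1$ blocks. So there are at most $t$ blocks.

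**Lemma 8.** *For any current $W$, there is a random script, with one instruction per block, whose result $W'$ satisfies*
$$\mathbf E\,F(T\mid W')\le p\,\mathbf E\big[F(W')-F(W)\big]+3\varepsilon.\tag{4}$$
*For a large item $o$, the instruction is a Pick, and its piece costs at most $c(o)+\eta$. For a light block $T_i$, it is a Collect. Its piece costs at most $A+1$, and its expected cost given the past is at most $a_i=c(T_i)/p+\eta$.*

*Proof.* Instruction $i$ will stop no later than the last item of $T_i$. So each instruction starts before the first item of its block.

Let $W^i$ be the random set after instruction $i$, with $W^0=W$. Let $T_{<i}=T_1\cup\dots\cup T_{i-1}$, and define
$$G_i=F(W^i)-F(W^{i-1}),\qquad r_i=F(T_i\mid W^i\cup T_{<i}),\qquad w_i=f(T_i\mid T_{<i}).$$
Submodularity gives $r_i\le w_i$ and $F(T\mid W')\le\sum_ir_i$. Also $\sum_iw_i\le1$ and $t(p+2)\eta\le\varepsilon$. So it suffices to ensure, given the past, that
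$$\mathbf E\,r_i\le p\,\mathbf E\,G_i+(p+2)\eta+2\varepsilon w_i.\tag{5}$$

*A large item $o$.* Let $\gamma$ be $h(o)$ rounded down to a multiple of $\eta$. Let $\hat c=c(o)$ if $o\in H$, and otherwise round $c(o)$ up to a multiple of $\eta$. The item $o$ passes the test, so Pick stops in time. Moreover, $r_i\le h(o)\le\gamma+\eta\le pG_i+\eta$.

*A light block.* For each $\theta$, imagine running the acceptance rule of Collect until the last item of $T_i$ has been processed or the accepted cost reaches $A$. Let $B_\theta$ be the accepted set, and call it *capped* if $c(B_\theta)\ge A$. We have $c(B_\theta)\le A+1$ and $h(B_\theta)\ge\theta c(B_\theta)$.

Let $\gamma$ be $h(B_\theta)$ rounded down to a multiple of $\eta$. Then Collect$(\theta,\gamma)$ stops in time. It returns a prefix $B$ of $B_\theta$ with
$$G_i=h(B)\ge h(B_\theta)-\eta\ge\theta c(B_\theta)-\eta.\tag{6}$$
If $B_\theta$ is not capped, every item of $T_i$ was accepted or failed the threshold test. In that case
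$$r_i\le h(T_i\mid B)\le h(T_i\mid B_\theta)+\eta\le\theta c(T_i)+\eta.\tag{7}$$

It remains to choose $\theta$. If $c(B_\eta)\le a_i$, use $\theta=\eta$. Since $a_i<2\le A$, this set is not capped, and (7) gives $r_i\le2\eta$.

Otherwise, note that $c(B_{1/\eta})\le\eta\le a_i$. So some grid value $\theta$ has
$$c(B_\theta)>a_i\ge c(B_{\theta+\eta}).$$
Choose randomly between these two thresholds so that the imagined set has expected cost exactly $a_i$. By (6), $\mathbf EG_i\ge\theta c(T_i)/p-\eta$. By Markov's inequality, the set is capped with probability at most $a_i/A\le2\varepsilon$. Using $r_i\le w_i$ when it is capped and (7) otherwise,
$$\mathbf E\,r_i\le\theta c(T_i)+2\eta+2\varepsilon w_i .$$
This proves (5). ∎

**Lemma 9.** *Suppose Lemma 8 is applied in $p$ passes. For each large item, replace the $p$ independent coins of its Pick pieces by a uniform choice of one of these $p$ pieces, some of which may be empty. This does not decrease $F$. With probability at least $1-\varepsilon$ over the scripts, every such choice, together with all Collect pieces, costs at most $c(T)+\Gamma$.*

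*Proof.* Treat one large item at a time. Fix all other randomness, and let $Q$ be the union of the other included pieces. Independent coins for the pieces $P_1,\dots,P_p$ give expected value at most $f(Q)+\frac1p\sum_jf(P_j\mid Q)$. This is exactly the expected value of a uniform choice.

The chosen Pick pieces exceed the total cost of the large items by at most $t\eta\le1$.

Let $C\le2A\Gamma$ be the total cost of the light blocks. The conditional means of the Collect costs sum to at most $C+pt\eta\le C+1$, and each cost lies in $[0,A+1]$. The deviations from these means are martingale differences, with total variance at most $(A+1)(C+1)\le6A^2\Gamma$. By Chebyshev's inequality, their sum exceeds $\Gamma/2$ with probability at most $24A^2/\Gamma\le\varepsilon$. Otherwise the total cost is at most $c(T)+2+\Gamma/2\le c(T)+\Gamma$. ∎

**Proof of (b) and (c).** Let $W_j$ be the random set after pass $j$, and let $u_j=1-\mathbf EF(W_j)$. Since $f(T)=1$, inequality (4) reads
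$$u_j\le p(u_{j-1}-u_j)+3\varepsilon .$$
Thus $u_j-3\varepsilon\le\frac p{p+1}(u_{j-1}-3\varepsilon)$, and $\mathbf EF(W_p)\ge\rho_p-3\varepsilon$.

Since $F\le1$, some sequence of scripts meets the cost bound of Lemma 9 and has $F(W_p)\ge\rho_p-4\varepsilon$. By Lemma 9, some union of its pieces has at least this value and meets the cost limit. ∎

### 5.4 Proof of (a)

Here we cannot afford to guess the costs of $H$. Recall that $p=A$. Pad $H$ to $\{o_1,\dots,o_p\}$ with dummy items of zero cost and zero value. The randomness defining $W$ will now also include a uniform permutation $\pi$ of $[p]$.

There are $p$ rounds of two passes each. In round $j$, the first pass executes a script, turning $W_{j-1}$ into $V_j$. We analyze it by Lemma 8 with target $L$. The second pass finds single-item pieces $z_{1,j},\dots,z_{p,j}$, and sets
$$x_j=z_{\pi(j),j},\qquad W_j=V_j\cup\{x_j\}.$$

To define these items, let $V_j^l$ for $l<j$ be the union of all pieces included in $V_j$ other than the piece $x_l$. For $l\ge j$, let $V_j^l=V_j$. Define the score
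$$\sigma_i(z)=\frac1p\sum_{l=1}^p\mathbb E\big[f(z\mid V_j^l)\ \big|\ \pi(j)=i\big]\in[0,1].$$

For each $i$, guess $\gamma_i$, the value of $\sigma_i(o_i)$ rounded down to a multiple of $\eta$. Let $z_{i,j}$ be the *cheapest* item with score at least $\gamma_i$, or a dummy if $\gamma_i=0$. These guesses multiply the number of runs by a constant.

For the correct guesses, $c(z_{i,j})\le c(o_i)$. Hence $x_1,\dots,x_p$ together cost at most $c(H)$, for every $\pi$.

We now bound the value, first for a fixed sequence of scripts. The set $V_j^l$ involves neither $\pi(l)$ nor $\pi(j)$. Swapping these two values shows that
$$\mathbb Ef(o_{\pi(l)}\mid V_j^l)=\mathbb Ef(o_{\pi(j)}\mid V_j^l).$$
Using submodularity and $p\eta\le\varepsilon$, we get
$$\begin{aligned}F(H\mid V_j)&\le\sum_l\mathbb Ef(o_{\pi(l)}\mid V_j^l)=\sum_i\sigma_i(o_i)\\&\le\sum_i\sigma_i(z_{i,j})+\varepsilon=\sum_l\mathbb Ef(x_j\mid V_j^l)+\varepsilon\\&=p\big[F(W_j)-F(V_j)\big]+D_j+\varepsilon,\end{aligned}\tag{8}$$
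where
$$D_j=\sum_{l<j}\mathbb E\big[f(x_j\mid V_j^l)-f(x_j\mid V_j)\big]\ge0 .$$

The error terms $D_j$ telescope. For $l<j$ we have $V_j=V_j^l\cup\{x_l\}$, so
$$f(x_j\mid V_j^l)-f(x_j\mid V_j)=f(x_l\mid V_j^l)-f(x_l\mid V_j^l\cup\{x_j\}).$$
For fixed $l$, the sets
$$V_l\subseteq V_{l+1}^l\subseteq V_{l+1}^l\cup\{x_{l+1}\}\subseteq V_{l+2}^l\subseteq\cdots$$
form a chain. So these differences sum, over $j>l$, to at most $f(x_l\mid V_l)$. Therefore
$$\sum_jD_j\le\sum_l\mathbb Ef(x_l\mid V_l)\le F(W_p)\le1.\tag{9}$$

Let $u_j=1-\mathbf EF(W_j)$. Since $f(H\cup L)=1$,
$$1-F(W_j)\le1-F(V_j)\le F(L\mid V_j)+F(H\mid V_j).$$
Inequalities (4) and (8) now give
$$u_j\le p(u_{j-1}-u_j)+4\varepsilon+\mathbf ED_j .$$
Unrolling this recurrence, and using (9) and $(p/(p+1))^{p+1}\le1/e$, we obtain
$$u_p\le\Big(\frac p{p+1}\Big)^p+4\varepsilon+\frac1{p+1}\le\frac1e+6\varepsilon .$$

Apply Lemma 9 with $T=L$, as in parts (b) and (c). Some run has a union of pieces with value at least $1-1/e-7\varepsilon$ and cost at most $c(H)+c(L)+\Gamma$. This set is feasible, and the algorithm made $2\lceil1/\varepsilon\rceil$ passes. ∎

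## 6. What remains open

The hidden constants in Theorem 3 are exponential in a polynomial of $p/\varepsilon$, whereas those in [10] are polynomial in $1/\varepsilon$. The nearly linear-time offline algorithm of [7] also has exponential dependence on $1/\varepsilon$. We do not know whether this is necessary.

We also do not know whether $\rho_p-\varepsilon$ is attainable for knapsack with exactly $p$ passes, nearly linear memory and no budget violation all at once. Each part of Theorem 3 relaxes one of these three requirements.

## References

1. S. Assadi, S. Khanna. Tight bounds on the round complexity of the distributed maximum coverage problem. SODA 2018.
2. D. Avdiukhin, G. Yaroslavtsev, S. Zhou. "Bring your own greedy"+max: near-optimal 1/2-approximations for submodular knapsack. arXiv:1910.05646.
3. A. Badanidiyuru, B. Mirzasoleiman, A. Karbasi, A. Krause. Streaming submodular maximization: massive data summarization on the fly. KDD 2014.
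4. A. Badanidiyuru, J. Vondrák. Fast algorithms for maximizing submodular functions. SODA 2014.
5. A. Chakrabarti, G. Cormode, A. McGregor. Robust lower bounds for communication and stream computation. STOC 2008.
6. A. Chakrabarti, A. Wirth. Incidence geometries and the pass complexity of semi-streaming set cover. arXiv:1507.04645.
7. A. Ene, H. L. Nguyen. A nearly-linear time algorithm for submodular maximization with a knapsack constraint. arXiv:1709.09767.
8. M. Feldman, A. Norouzi-Fard, O. Svensson, R. Zenklusen. The one-way communication complexity of submodular maximization with applications to streaming and robustness. J. ACM, 2023. arXiv:2003.13459.
9. M. Hajiaghayi, D. Mittal, M. Monemizadeh. Near-optimal streaming submodular maximization over matroids. arXiv:2612.11684.
10. C.-C. Huang, N. Kakimura. Multi-pass streaming algorithms for monotone submodular function maximization. arXiv:1802.06212.
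11. C.-C. Huang, N. Kakimura. Improved streaming algorithms for maximizing monotone submodular functions under a knapsack constraint. Algorithmica, 2021.
12. C.-C. Huang, N. Kakimura, S. Mauras, Y. Yoshida. Approximability of monotone submodular function maximization under cardinality and matroid constraints in the streaming model. arXiv:2002.05477.
13. R. Kumar, B. Moseley, S. Vassilvitskii, A. Vattani. Fast greedy algorithms in MapReduce and streaming. SPAA 2013.
14. A. McGregor, H. T. Vu. Better streaming algorithms for the maximum coverage problem. ICDT 2017. arXiv:1610.06199.
15. N. Nisan, A. Wigderson. Rounds in communication complexity revisited. SIAM J. Comput., 1993.
16. A. Norouzi-Fard, J. Tarnawski, S. Mitrović, A. Zandieh, A. Mousavifar, O. Svensson. Beyond 1/2-approximation for submodular maximization on massive data streams. ICML 2018. arXiv:1808.01842.
17. R. Udwani. Submodular order functions and assortment optimization. arXiv:2107.02743.
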